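\documentclass[11pt]{article}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\VV}{\mathcal V}
\newcommand{\KK}{\mathcal K}
\newcommand{\GG}{\mathcal G}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
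\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\title{Order types of sets of log canonical volumes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the order type of the set $\VV_n(I)$ of volumes of log
canonical pairs of general type, for every dimension $n\ge2$ and every
coefficient set $I$ satisfying the descending chain condition. If $I$
has no accumulation point below $1$, then
\[
 |\VV_n(I)|=\omega^{\omega^n}.
\]
This covers empty, reduced and standard boundaries. In particular the
numbers $K^2$ of stable surfaces have order type $\omega^{\omega^2}$.
The full order type is already attained by klt pairs with ample log
canonical divisor. For the ratios $\vol(K_X)/\#G$, where $G$ is a finite
group of automorphisms of a smooth variety of general type, we obtain
the smaller value $\omega^\omega$. The upper bounds are in the spirit of a counting
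scheme that Weiermann devised for Skolem functions. The geometric
inputs are theorems of Hacon--McKernan--Xu and
Birkar--Cascini--Hacon--McKernan.
\end{abstract}

\tableofcontents

\section{Introduction}

In 1994 Alexeev proved that the volumes of log canonical surfaces
satisfy the descending chain condition (DCC) whenever their boundary
coefficients do \cite{Ale}. Koll\'ar had conjectured this in every
dimension, and Hacon, McKernan and Xu proved the conjecture
\cite{HMX13,HMX14}. Each such set of volumes is therefore well ordered,
and its order type is a countable ordinal which records how deeply the
volumes accumulate. For hyperbolic $3$-manifolds the corresponding
ordinal is $\omega^\omega$, by the theorem of J{\o}rgensen and Thurston
\cite{Thu}. We compute the ordinal for log canonical volumes.

For a DCC set $I\subseteq[0,1]$, let $\VV_n(I)$ be the set of positive
numbers $\vol(K_X+\Delta)$, where $(X,\Delta)$ is a projective log
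canonical pair of dimension $n$ and the nonzero coefficients of $\Delta$
lie in $I$. Let $\KK_n(I)$ be the subset coming from klt pairs with
$K_X+\Delta$ ample. The order type of a well-ordered set $S$ is written
$|S|$.

Blache \cite{Bla} and Koll\'ar \cite{Kol} gave examples of accumulation
for surfaces without boundary. Alexeev and Liu characterised the
accumulation points of $\VV_2(I)$, and proved that its derived sets of
all finite orders are nonempty \cite[Theorems 1.1 and 6.2]{AL}. In
ordinal terms,
\[
 |\VV_2(\varnothing)|\ge\omega^\omega .
\]
Filipazzi showed in all dimensions that the volumes form a closed set
if $I$ is closed and contains $1$, and a discrete set for
$\epsilon$-log canonical pairs with $I$ finite \cite{Fil}. Shao then
found, for every $n\ge2$, a single number lying in all the derived sets
of finite order \cite[Theorem 1.2]{Shao}; see \cite{LS} for recent work
on small accumulation points of higher order. These results leave open
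how far the sequence of derived sets continues. To our knowledge, no
upper bound other than countability was available, even for surfaces
without boundary.

Let $C$ be the closure of $I\cup\{0,1\}$. If the points of
$C\setminus\{1\}$ have a largest Cantor--Bendixson rank $r$, our main
result reads
\[
 |\KK_n(I)|=|\VV_n(I)|=\omega^{\omega^{r+n}}\qquad(n\ge2).
\]
If their ranks have a supremum $\mu$ which is not attained, the common
value is $\omega^{\omega^{\mu+1}}$. For finite sets and for the standard
set $\{1-1/m:m\ge1\}$ we have $r=0$. In that case the ranks of the points
in the closure of the volume set are exactly the ordinals below
$\omega^n$. The same formulas hold for stable pairs. We also show that
the ratios $\vol(K_X)/\#G$ considered in \cite{HMX13} have order type
$\omega^\omega$.

The upper bound is in the spirit of a scheme in Weiermann's work on
Skolem's exponential functions \cite{Wei}. He counts families whose
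members agree with a reference up to a prescribed accuracy. Such a
family is covered by finitely many cells, each with finitely many slots
carrying simpler problems of the same kind, and the resulting ordinal
bounds do not depend on the reference or on the accuracy. We use no
theorem of \cite{Wei}, but our argument for pluricanonical
forms has a similar shape. The asymptotic expansion corresponds to the conditions that a
pair imposes on a form along monomial valuations. The conditions with
weights at most $q$ determine the volume up to $O(1/q)$. Once one
nontrivial condition is fixed, the others fall into finitely many slots,
each having smaller dimension or fewer coefficients. Compactness plays
the part of K\"onig's lemma.

The reduction to monomial valuations on a fixed model goes back to
Alexeev and to \cite[\S5]{HMX13}. Ordinals of the shape
$\omega^{\omega^{n-1}}$ are familiar from the study of monomial ideals
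by Aschenbrenner and Pong \cite{AP} and by Altman and Weiermann
\cite{AW}. For the lower bound we compute volumes explicitly on
hyperplane arrangements. We then contract the reduced boundary by a
higher-dimensional version of a construction in \cite[\S3]{AL}.

\section{Conventions and proof structure}

We work over $\mathbb C$ and use the terminology of \cite{KM}, allowing
real coefficients. For an $\R$-divisor $D$ on a normal projective
$n$-fold,
\[
 \vol(D)=\limsup_{m\to\infty}\frac{n!\,h^0(\lfloor mD\rfloor)}{m^n}.
\]
We regard $H^0(X,\lfloor m(K_X+\Delta)\rfloor)$ as the space of rational
$m$-canonical forms $s$ such that $\ord_Es+m\,\Delta_E\ge0$ for all prime
divisors $E$ on $X$. Here $\Delta_E$ is the coefficient of $E$ in
$\Delta$. Put $\N=\{0,1,\ldots\}$, $\Z_+=\{1,2,\ldots\}$ and
$\one=(1,\ldots,1)$.

The symbol $\oplus$ denotes the natural sum of ordinals. All other
ordinal operations are the ordinary ones. For a metrizable space $S$,
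the rank $\rk_S(y)$ is the largest $\alpha$ such that $y$ lies in the
$\alpha$th derived set of $S$, or $\infty$ if $y$ lies in all of them.
For nonempty compact $S$ put $\rho(S)=\max_y\rk_S(y)$.

Throughout, $n\ge2$ and the DCC set $I$ are fixed, and
\begin{equation}\label{eq:theta}
 C=\overline{I\cup\{0,1\}},\qquad
 \tau=\sup\{\rk_C(c)+(n-1):c\in C,\ c<1\},\qquad
 \theta=\omega^\tau .
\end{equation}
Our aim is to show that the volume sets have order type
$\omega^{\theta\cdot\omega}=\omega^{\omega^{\tau+1}}$.

Sections \ref{sec:regions} and \ref{sec:models} express all volumes below
a given bound by finitely many continuous functions, each with one
argument for every stratum of a fixed pair. Sections \ref{sec:cells} and
\ref{sec:uniform} show that each stratum contributes at most $\theta$ to
the rank. Sections \ref{sec:ladders} and \ref{sec:remove} show that any
number of strata can contribute $\theta$ simultaneously.

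\section{Order and geometric inputs}

We use the following standard facts about ordinals and derived sets.

\begin{enumerate}[label=\textup{(O\arabic*)},leftmargin=4em]
\item If $S\subseteq\R$ is well ordered, so is $\overline S$. If
$\rk_{\overline S}(y)\ge\alpha\ge1$, then
$|S\cap(y-\epsilon,y)|\ge\omega^\alpha$ for all $\epsilon>0$. If $S$ is
bounded and $\rho(\overline S)\le\alpha$, then $|S|<\omega^{\alpha+1}$.
\item On compact metrizable spaces, $\rho$ is monotone under inclusion,
and its value on a finite union is the maximum of its values on the
pieces. A metrizable continuous image of $S_1\times\cdots\times S_l$ has
$\rho\le\rho(S_1)\oplus\cdots\oplus\rho(S_l)$.
\item The ordinals below a power of $\omega$ are closed under $\oplus$.
The sum $\alpha_1\oplus\cdots\oplus\alpha_l$ is the least ordinal
exceeding all the sums obtained by lowering one $\alpha_i$.
\end{enumerate}

A \emph{model} is a smooth projective $n$-fold $Z$ with a reduced simple
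normal crossing divisor $B$. A \emph{stratum} is an irreducible component
$W$ of an intersection of $k=k(W)\ge1$ components of $B$. Let
$x_1,\ldots,x_k$ be their equations at the generic point of $W$. For
$v\in\Z_+^k$, let $\nu_{W,v}$ be the monomial valuation with
$\nu_{W,v}(x_i)=v_i$. If $v$ is primitive, this is the order of vanishing
along a prime divisor $E_{W,v}$ over $Z$. The geometric inputs are as
follows.

\begin{enumerate}[label=\textup{(G\arabic*)},leftmargin=4em]
\item The divisors over a model $(Z,B)$ with log discrepancy $0$ are the
$E_{W,v}$. All others have log discrepancy at least $1$. Any finitely many
$E_{W,v}$ are extracted by a sequence $Y\to Z$ of blow-ups of strata, and
the reduced preimage $B_Y$ of $B$ consists of divisors $E_{W,v}$
(see \cite[\S2.3 and Lemma 2.45]{KM}).
\item The set $\VV_n(I)$ is well ordered. For each $w>0$, the pairs
defining $\VV_n(I)\cap(0,w]$ are log birationally bounded
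(\cite[Theorem 1.3]{HMX14} with \cite[Theorem 3.1]{HMX13}; see also the
proof of \cite[Theorem 1.2]{Fil}). After the standard modifications in
the proof of \cite[Theorem 1.9]{HMX13}, this has the following form.
There are finitely many projective families of models
$(\mathcal Z,\mathcal B)\to T$, with $T$ smooth and irreducible, in which
$\mathcal Z$ and all strata are smooth over $T$ with irreducible fibres.
Each pair $(X,\Delta)$ in question admits a birational map
$Z_t\dashrightarrow X$ from a fibre of one of them, such that $B_t$
contains the strict transform of $\Delta$ and every divisor contracted by
the map.
\item If $(\mathcal Y,\mathcal D)\to T$ is projective, log canonical and
has simple normal crossings over a smooth irreducible $T$, then
$\vol(K_{Y_t}+D_t)$ is independent of $t$ \cite[Theorem 1.8(3)]{HMX13}.
Real coefficients are allowed, by continuity of the volume.
\item A projective klt pair $(Y,\Theta)$ with $K_Y+\Theta$ big has a log
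canonical model \cite[Theorem 1.2]{BCHM}. Thus there is a birational
contraction $Y\dashrightarrow X$ such that, for the pushforward
$\Theta_X$, the pair $(X,\Theta_X)$ is klt, $K_X+\Theta_X$ is ample, and
the two pairs have the same spaces of $m$-canonical forms.
\end{enumerate}

The next lemma turns local estimates into global ones. It is essential
that the bound $\beta$ be the same for all the neighbourhoods.

\begin{lemma}[One exceptional point]\label{lem:exceptional}
Let $f$ be a continuous map from a compact metrizable space $S$ to a
metric space, let $s_0\in S$, and let $\beta$ be an ordinal. Suppose that
each $s\ne s_0$ has a compact neighbourhood $U$ with $\rho(f(U))<\beta$.
Then $\rho(f(S))\le\beta$.
\end{lemma}
\begin{proof}
A point $y\ne f(s_0)$ of $f(S)$ has a closed neighbourhood which misses
$f(s_0)$. Its preimage is compact, and so is covered by finitely many of
the sets $U$. By (O2), $y$ has rank below $\beta$. The $\beta$th derived
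set of $f(S)$ therefore has at most one point.
\end{proof}

\section{Regions and comparison at a prescribed accuracy}
\label{sec:regions}

\begin{definition}
A \emph{region} is a closed set $\Gamma\subseteq\R_{\ge0}^k$ which
satisfies $\Gamma+\R_{\ge0}^k=\Gamma$ and contains every $u\ge0$ with
$\sum u_i\ge1$. The formula
\[
 \dist(\Gamma,\Gamma')=\inf\{\eta\ge0:
 \Gamma+\eta\one\subseteq\Gamma',\ \Gamma'+\eta\one\subseteq\Gamma\}
\]
defines a metric on the set of regions, bounded by $1$. For
$F\subseteq\Z_+^k$ and $\varphi:F\to[0,1]$, put
\[
 \Gamma(\varphi)=\{u\in\R_{\ge0}^k:
 \ip uv\ge1-\varphi(v)\text{ for all }v\in F\}.
\]
\end{definition}

The set $\Gamma(\varphi)$ is a region, and a value $\varphi(v)=1$ imposes
no condition. Intersection of regions is continuous, since
\[
 \dist(\Gamma_1\cap\Gamma_2,\Gamma_1'\cap\Gamma_2')
 \le\max_i\dist(\Gamma_i,\Gamma_i').
\]

\begin{lemma}[Truncation]\label{lem:trunc}
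Let $q\ge1$. If $|\varphi(v)-\psi(v)|\le1/q$ for all $v\in F$ with
$\max_iv_i\le q$, then $\dist(\Gamma(\varphi),\Gamma(\psi))\le1/q$. In
particular $\varphi\mapsto\Gamma(\varphi)$ is continuous for the product
topology on $[0,1]^F$.
\end{lemma}
\begin{proof}
Let $u\in\Gamma(\varphi)$ and $u'=u+\one/q$. If $\max v_i\le q$, then
$\ip{u'}v\ge1-\varphi(v)+1/q\ge1-\psi(v)$. Otherwise $\ip{u'}v\ge1$.
Hence $u'\in\Gamma(\psi)$. Now interchange $\varphi$ and $\psi$.
\end{proof}

Fix a model $(Z,B)$ and put $L=K_Z+B$. Let $\mathbf\Gamma=(\Gamma_W)_W$
assign a region in $\R^{k(W)}$ to each stratum. Denote by
$\mathfrak a_W(m\Gamma_W)$ the ideal of $\mathcal O_{Z,W}$ generated by
the monomials $x^u$ with $u\in\N^{k(W)}\cap m\Gamma_W$. Define
\[
 \begin{gathered}
 R_m(\mathbf\Gamma)=\{s\in H^0(Z,mL):
 s\in\mathfrak a_W(m\Gamma_W)\text{ for all }W\},\\
 \vol(\mathbf\Gamma)=\limsup_{m\to\infty}
 \frac{n!\dim R_m(\mathbf\Gamma)}{m^n}.
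 \end{gathered}
\]

\begin{proposition}[Accuracy of the volume]\label{prop:lipschitz}
There is a constant $\kappa$, depending only on $(Z,B)$, such that
\[
 |\vol(\mathbf\Gamma)-\vol(\mathbf\Gamma')|
 \le\kappa\max_W\dist(\Gamma_W,\Gamma'_W).
\]
\end{proposition}
\begin{proof}
Choose a very ample divisor $H$ such that $H-L$ is base point free and
some nonzero $h\in H^0(Z,H)$ vanishes on $B$. Suppose that $0<\eta\le1$
and $\Gamma_W+\eta\one\subseteq\Gamma'_W$ for all $W$. Put
$j=\lceil\eta m\rceil\le m$. Let $R'$ be the space of sections of $mL+jH$
lying in all the ideals $\mathfrak a_W(m\Gamma'_W)$. At each stratum $h$
is divisible by $x_1\cdots x_k$, so multiplication by $h^j$ embeds
$R_m(\mathbf\Gamma)$ in $R'$.

Take distinct general members $D_1,\ldots,D_j$ of the linear system of
$H$. They contain no stratum, so their equations are units in every
$\mathcal O_{Z,W}$. Division by these equations embeds in
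$R_m(\mathbf\Gamma')$ the subspace of $R'$ that vanishes on all the
$D_i$. Since $2mH-(mL+jH)$ is base point free, this subspace has
codimension at most
\[
 \sum_{i=1}^jh^0(D_i,(mL+jH)|_{D_i})
 \le\sum_{i=1}^jh^0(D_i,2mH|_{D_i})\le j\kappa'm^{n-1}.
\]
For large $m$, Serre vanishing gives
$h^0(D_i,2mH|_{D_i})=h^0(2mH)-h^0((2m-1)H)$, so $\kappa'$ depends only on
$Z$ and $H$. It follows that
$\vol(\mathbf\Gamma')\ge\vol(\mathbf\Gamma)-n!\,\kappa'\eta$. The
assertion follows by symmetry.
\end{proof}

\section{Reduction to finitely many models}\label{sec:models}

A \emph{system} on $(Z,B)$ is a tuple $\varphi=(\varphi_W)_W$ of maps
$\varphi_W:\Z_+^{k(W)}\to[0,1]$. It is \emph{finite} if it takes the value
$1$ except at finitely many primitive vectors. We write $R_m(\varphi)$ and
$\vol(\varphi)$ for the objects attached to the regions
$\Gamma(\varphi_W)$. Membership in a monomial ideal can be tested term by
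term in the completed local ring. Therefore
\begin{equation}\label{eq:sections}
 R_m(\varphi)=\{s\in H^0(Z,mL):
 \nu_{W,v}(s)\ge m(1-\varphi_W(v))\text{ for all }W,v\}.
\end{equation}

A section $s$ of $mL$ is also an $m$-canonical form. Let $E$ be a divisor
over $Z$ with log discrepancy $a(E)$. The order $\ord_Es$ of the form and
the order $\nu_E(s)$ of the section are related by
\begin{equation}\label{eq:orders}
 \ord_Es=\nu_E(s)+m(a(E)-1).
\end{equation}
For $c\ge0$, the condition $\ord_Es+mc\ge0$ is thus automatic if
$a(E)\ge1$. If $a(E)=0$, it says that $\nu_E(s)\ge m(1-c)$.

\begin{lemma}[Pairs and finite systems]\label{lem:pairs}
Let $g:Y\to Z$ be a birational morphism with $Y$ smooth and projective.
Let $\Delta_Y$ have coefficients in $[0,1]$ and satisfy
$g_*\Delta_Y\le B$. Let $\varphi_W(v)$ be the coefficient of $E_{W,v}$ in
$\Delta_Y$ if $v$ is primitive and $E_{W,v}$ is a divisor on $Y$, and let
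it be $1$ otherwise. Then $\varphi$ is finite and
\[
 H^0(Y,\lfloor m(K_Y+\Delta_Y)\rfloor)=R_m(\varphi)\qquad(m\ge1).
\]
Every finite system arises in this way, with $g$ a sequence of blow-ups of
strata and $\Delta_Y$ supported on $B_Y$.
\end{lemma}
\begin{proof}
A divisor $E_{W,v}$ on $Y$ is $g$-exceptional or a component of the strict
transform of $B$, so there are finitely many. Since $g_*\Delta_Y\le B$,
the forms on the left belong to $H^0(Z,mL)$. The equality now follows from
(G1), \eqref{eq:sections} and \eqref{eq:orders}. For the last assertion,
use (G1) to extract the divisors at which $\varphi<1$, and give each
component of $B_Y$ its value under $\varphi$.
\end{proof}

In a family from (G2), the strata of different fibres correspond to one
another. A system on one fibre is therefore a system on every fibre.

\begin{lemma}[Independence of the fibre]\label{lem:fibre}
For every system $\varphi$, the number $\vol(\varphi)$ is the same on all
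fibres of such a family.
\end{lemma}
\begin{proof}
If $\varphi$ is finite, perform the blow-ups of Lemma \ref{lem:pairs} on
the strata of $(\mathcal Z,\mathcal B)$. The resulting pair has simple
normal crossings over $T$, and (G3) applies.

In general, change $\varphi$ to $1$ at all vectors with an entry greater
than $q$. Each remaining condition at a nonprimitive vector can be divided
by the greatest common divisor of its entries. The new regions are thus
those of a finite system. Let $q\to\infty$, and apply Lemma
\ref{lem:trunc} and Proposition \ref{prop:lipschitz} on each fibre.
\end{proof}

\begin{proposition}[Finitely many models]\label{prop:models}
For every $w>0$ there are finitely many models such that each element of
$\VV_n(I)\cap(0,w]$ equals $\vol(\varphi)$ for a $C$-valued system
$\varphi$ on one of them.
\end{proposition}
\begin{proof}
Choose one fibre in each of the families in (G2). Given $(X,\Delta)$ and
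$Z_t\dashrightarrow X$ as there, take a common resolution $f:Y\to X$,
$g:Y\to Z_t$. Let $\Delta_Y$ be the strict transform of $\Delta$ plus the
reduced exceptional divisor of $f$. Since $(X,\Delta)$ is log canonical,
$K_Y+\Delta_Y-f^*(K_X+\Delta)$ is effective and $f$-exceptional. Hence
$\vol(K_Y+\Delta_Y)=\vol(K_X+\Delta)$. By (G2) we have
$g_*\Delta_Y\le B_t$. Lemma \ref{lem:pairs} gives a system on $Z_t$ with
values in $I\cup\{0,1\}$ and the required volume. Lemma \ref{lem:fibre}
moves it to the chosen fibre.
\end{proof}

\section{Faces and their cells}\label{sec:cells}

A \emph{face of dimension $j$} in $\Z_+^k$ is a set
\[
 F=v_0+\sum_{i\in\sigma}\N e_i,\qquad
 v_0\in\Z_+^k,\quad\sigma\subseteq\{1,\ldots,k\},\quad\#\sigma=j.
\]
For $v\in F$ put $F_v=v+\sum_{i\in\sigma}\N e_i$. The difference
$F\setminus F_v$ is a finite disjoint union of faces of dimension $j-1$.
Indeed, one sorts its points by the first coordinate in which they are
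smaller than $v$, and by the value of that coordinate.

For a nonempty compact set $J\subseteq C$, put
\[
 J^+=J\cup\{1\},\qquad J_{\le c}=J\cap[0,c],\qquad
 \GG(F,J)=\{\Gamma(\varphi):\varphi\in J^F\}.
\]
Since $J$ is well ordered, $J_{\le c}$ is open as well as closed in $J$.
The family $\GG(F,J)$ is compact by Lemma \ref{lem:trunc}. For compact
families of regions, let $\GG\wedge\GG'$ consist of the intersections
$\Gamma\cap\Gamma'$ with $\Gamma\in\GG$ and $\Gamma'\in\GG'$. By (O2),
\begin{equation}\label{eq:wedge}
 \rho(\GG\wedge\GG')\le\rho(\GG)\oplus\rho(\GG'),\qquad
 \rho(\GG(\{v\},J))\le\rho(J).
\end{equation}

\begin{lemma}[The slots of a cell]\label{lem:cell}
Let $F$ be a face of dimension $j\ge1$, and let $v\in F$ and $c\in J$. The
cell $U=\{\psi\in J^F:\psi(v)\le c\}$ is compact and open in $J^F$. There
are finitely many faces $F^1,\ldots,F^l$ of dimension $j-1$ such that
\[
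 \Gamma(U)\subseteq
 \GG(F_v,J_{\le c})\wedge\GG(F^1,J)\wedge\cdots\wedge\GG(F^l,J).
\]
\end{lemma}
\begin{proof}
The first assertion holds because $J_{\le c}$ is open and closed in $J$.
Let $\psi\in U$, $u\in\Gamma(\psi)$ and $v'\in F_v$. Then
$\ip u{v'}\ge\ip uv\ge1-c$. We can therefore replace $\psi$ by
$\min(\psi,c)$ on $F_v$ without changing its region. Now restrict it to
$F_v$ and to the faces which partition $F\setminus F_v$.
\end{proof}

\section{The uniform rank estimates}\label{sec:uniform}

We begin with coefficients bounded away from $1$. The estimate depends
neither on the position of the face nor on that of the coefficient set.

\begin{proposition}[Uniform face estimate]\label{prop:face}
Let $J\subseteq C\setminus\{1\}$ be nonempty and compact, with
$\rho(J)\le\gamma$. For every face $F$ of dimension $j\ge1$,
\[
 \rho(\GG(F,J^+))<\omega^{\gamma+j}.
\]
\end{proposition}
\begin{proof}
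We use induction on $j$ and, for fixed $j$, on $\gamma$. The set $J$ has
finitely many points of rank $\gamma$. Cutting it immediately to the right
of each of them gives finitely many compact pieces $J_i$. Each piece either
has $\rho(J_i)<\gamma$, or has its maximum as its only point of rank
$\gamma$. By sorting the values of a map among the pieces, we get
\[
 \GG(F,J^+)\subseteq\bigwedge_i\GG(F,J_i^+).
\]
By \eqref{eq:wedge}, (O3) and the induction on $\gamma$, we may assume that
$c=\max J$ is the only point of rank $\gamma$ in $J$.

Put $\beta=\omega^{\gamma+(j-1)}$. If $c'\in J$ and $c'<c$, then
$\gamma'=\rho(J_{\le c'})<\gamma$. For all faces $F'$ of dimension $j$, the
induction on $\gamma$ therefore gives
\begin{equation}\label{eq:smaller}
 \rho(\GG(F',J_{\le c'}))<\omega^{\gamma'+j}\le\beta .
\end{equation}

Suppose first that $j\ge2$. By the induction on $j$, a slot of dimension
$j-1$ with values in $J$ or $J^+$ has $\rho<\beta$. Let $F'$ be any face of
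dimension $j$. A map in $J^{F'}$ other than the constant $c$ lies in a cell
$\{\psi(v)\le c'\}$ with $c'\in J$, $c'<c$. By Lemma \ref{lem:cell} and
\eqref{eq:smaller}, the image of this cell has $\rho<\beta$. Lemma
\ref{lem:exceptional} yields
\[
 \rho(\GG(F',J))\le\beta .
\]
Next, a map in $(J^+)^F$ other than the constant $1$ lies in a cell
$\{\psi(v)\le c\}$. This cell has the slot $\GG(F_v,J)$ and finitely many
slots of dimension $j-1$. Its image thus has $\rho<\beta\cdot2$. A second
application of Lemma \ref{lem:exceptional} gives
$\rho(\GG(F,J^+))\le\beta\cdot2<\omega^{\gamma+j}$.

Now let $j=1$, so that $\beta=\omega^\gamma$. We claim that
\begin{equation}\label{eq:row}
 \rho(\GG(F',J))\le\beta\cdot2
\end{equation}
for every face $F'=\{v_t=v_0+te_i:t\in\N\}$. If $\gamma=0$, then $J=\{c\}$
and the family has one member. Otherwise $c$ is a limit point of $J$. A map
in $J^{F'}$ other than the constant $c$ lies in a cell
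$U=\{\psi(v_s)\le c_1\}$ with $c_1\in J$, $c_1<c$. Choose $c'\in J$ with
\[
 c-\frac{c-c_1}{s+1}\le c'<c .
\]
Let $\psi\in U$ and $u\in\Gamma(\psi)$. The function $t\mapsto\ip u{v_t}$
is affine and nondecreasing. It is at least $1-c$ at $t=0$, and at least
$1-c_1$ at $t=s$. Hence it is at least $1-c'$ for all $t\ge1$. Replacing
$\psi(v_t)$ by $\min(\psi(v_t),c')$ for $t\ge1$ thus leaves the region
unchanged, and
\[
 \Gamma(U)\subseteq\GG(\{v_0\},J)\wedge\GG(F'_{v_1},J_{\le c'}).
\]
The first slot has $\rho\le\gamma\le\beta$, and the second has $\rho<\beta$
by \eqref{eq:smaller}. So $\rho(\Gamma(U))<\beta\cdot2$, and Lemma
\ref{lem:exceptional} proves \eqref{eq:row}.

Finally, take a map in $(J^+)^F$ other than the constant $1$, and let $v$ be
the first point of $F$ at which its value is not $1$. The maps with this
same first point form a compact open set, because $1$ is isolated in $J^+$.
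As in Lemma \ref{lem:cell}, their regions belong to $\GG(F_v,J)$. By
\eqref{eq:row} and Lemma \ref{lem:exceptional},
$\rho(\GG(F,J^+))\le\beta\cdot2+1<\omega^{\gamma+1}$.
\end{proof}

We now admit all coefficients. The proof also shows why accumulation at $1$
plays no part in the definition \eqref{eq:theta}.

\begin{proposition}[The cost of one stratum]\label{prop:stratum}
For $1\le k\le n$ we have $\rho(\GG(\Z_+^k,C))\le\theta$.
\end{proposition}
\begin{proof}
A map other than the constant $1$ lies in a cell $U=\{\psi(v)\le c\}$ with
$c\in C$, $c<1$. Choose an integer $q\ge\max_iv_i/(1-c)$. The condition
$\ip uv\ge1-c$ implies $\sum u_i\ge1/q$, and hence
\[
 \ip u{v'}\ge\frac{\min_iv'_i}q\ge\frac1q\qquad(v'\in\Z_+^k).
\]
For $\psi\in U$, change $\psi(v')$ to $1$ whenever $\min_iv'_i>q$ or
$\psi(v')>1-1/q$. The value at $v$ is not affected. By the displayed
inequality, only redundant conditions have been removed.

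Put $J=C\cap[0,1-1/q]$ and $\gamma=\rho(J)$. The vectors with
$\min_iv'_i\le q$ form a finite union of faces $F^1,\ldots,F^l$ of dimension
$k-1$, and we have shown that
\[
 \Gamma(U)\subseteq\GG(F^1,J^+)\wedge\cdots\wedge\GG(F^l,J^+).
\]
Since $J$ is open in $C$, the ordinal $\gamma$ is the rank in $C$ of a point
below $1$. If $k\ge2$, each slot has $\rho<\omega^{\gamma+(k-1)}\le\theta$
by Proposition \ref{prop:face}. If $k=1$, each slot has
$\rho\le\gamma<\omega^{\gamma+1}\le\theta$, because $n\ge2$. In both cases
$\rho(\Gamma(U))<\theta$, and Lemma \ref{lem:exceptional} applies.
\end{proof}

\begin{corollary}[Upper bound]\label{cor:upper}
For each $w>0$ there is an integer $N$ such that $\VV_n(I)\cap(0,w]$ lies in
a compact subset of $\R$ with $\rho\le\theta\cdot N$.
\end{corollary}
\begin{proof}
Let $N$ bound the number of strata of the models in Proposition
\ref{prop:models}. On each of them, the volume is a continuous function on
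$\prod_W\GG(\Z_+^{k(W)},C)$, by Proposition \ref{prop:lipschitz}. Apply
Proposition \ref{prop:stratum} and (O2) to the union of the images.
\end{proof}

\section{Ladders on a hyperplane arrangement}\label{sec:ladders}

In this section and the next, fix $N\ge2$ and put $d=N+n+1$. Let $Z=\PP^n$,
and let $B=B_1+\cdots+B_d$ be a sum of hyperplanes in general position, so
that $L=\mathcal O(N)$. Among the $\binom dn\ge N$ zero-dimensional strata,
choose distinct points $P_1,\ldots,P_N$. For a map
$\varphi:\Z_+^n\to[0,1]$ which is $1$ at all but finitely many vectors,
define its \emph{deficit} by means of Lebesgue measure:
\[
 \delta(\varphi)=n!\,\operatorname{Leb}
 \bigl(\R_{\ge0}^n\setminus\Gamma(\varphi)\bigr)\in[0,1].
\]

\begin{lemma}[Additivity of deficits]\label{lem:deficit}
If a finite system $\varphi$ is identically $1$ on all strata other than
$P_1,\ldots,P_N$, then
\[
 \vol(\varphi)=N^n-\sum_{j=1}^N\delta(\varphi_{P_j})>0 .
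\]
\end{lemma}
\begin{proof}
Choose linear forms $\ell_i$ vanishing at $P_i$ and at no other $P_j$. The
products of $\prod_{i\ne j}\ell_i^m$ with forms of degree $m$ give all
elements of $\mathcal O_{P_j}/\mathfrak m_{P_j}^m$, and vanish to order $m$
at the other chosen points. Hence $H^0(Z,mL)$ surjects onto the direct sum
of these $N$ quotients.

The ideal imposed at $P_j$ contains $\mathfrak m_{P_j}^m$. The codimension
of $R_m(\varphi)$ in $H^0(Z,mL)$ is therefore the sum over $j$ of the number
of points of $\N^n$ outside $m\Gamma(\varphi_{P_j})$. The complement of
$\Gamma(\varphi_{P_j})$ in the orthant is a finite union of simplices, so
this number is $\delta(\varphi_{P_j})m^n/n!+o(m^n)$. Positivity follows from
$N^n>N$.
\end{proof}

For each ordinal $\gamma$ which is the rank in $C$ of a point below $1$, fix
a set $J_\gamma\subseteq(I\cup\{0\})\setminus\{1\}$ of order type
$\omega^\gamma$ such that
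\begin{equation}\label{eq:ratio}
 1-c'\le2(1-c)\qquad(c,c'\in J_\gamma).
\end{equation}
For $\gamma=0$ take $J_0=\{0\}$. For $\gamma\ge1$, apply (O1) in a small
interval to the left of the point in question. Order
\[
 \Lambda_\gamma=\N^{n-1}\times J_\gamma
\]
lexicographically, comparing the coordinate in $J_\gamma$ last. Its order
type is $\omega^\gamma\cdot\omega^{n-1}=\omega^{\gamma+(n-1)}$. The supremum
of these types is $\theta$.

Put $M=4n$. For $a\in\N^{n-1}$ and a prime $p>M$, the vector
\[
 v(a,p)=(M^{a_1},\ldots,M^{a_{n-1}},p)
\]
is primitive.

\begin{definition}
A \emph{ladder} $\Phi$ consists of a finite, possibly empty, sequence
$(a^1,c_1)>\cdots>(a^s,c_s)$ in a single $\Lambda_\gamma$, together with
primes $M<p_1<\cdots<p_s$. We identify it with the map which takes the value
$c_i$ at $v(a^i,p_i)$ and the value $1$ elsewhere. Its \emph{height} is the
order type of the set of predecessors of $(a^s,c_s)$ in $\Lambda_\gamma$.
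The empty ladder has height $\theta$.
\end{definition}

\begin{lemma}[Descending a ladder]\label{lem:ladder}
Let $\Phi$ be a ladder of height $\alpha$, and let $\beta<\alpha$. For each
sufficiently large prime $p$ there is a ladder $\Phi_p$ of height $\beta$
with
\[
 \delta(\Phi)<\delta(\Phi_p)\le\delta(\Phi)+1/p .
\]
\end{lemma}
\begin{proof}
Let $(a,c)$ be the element at position $\beta$ in the set $\Lambda_\gamma$
used by $\Phi$. If $\Phi$ is empty, first choose $\gamma$ with
$\beta<|\Lambda_\gamma|$. Append $(a,c)$ and $p$ to $\Phi$. The new condition
removes the simplex $\{u\ge0:\ip u{v(a,p)}<1-c\}$, whose measure is at most
$1/(n!\,p)$. This gives the second inequality.

If $a^i=a$, then $c_i>c$. We can therefore choose a real number $b$ with
$(1-c)/2<b<1-c$ which exceeds $1-c_i$ for all such $i$. Put
\[
 u=\frac b{n-1}\,(M^{-a_1},\ldots,M^{-a_{n-1}},0).
\]
Then $\ip u{v(a,p)}=b<1-c$. If $a^i=a$, we have
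$\ip u{v(a^i,p_i)}=b>1-c_i$. If $a^i\ne a$, some coordinate of $a^i$ exceeds
the corresponding coordinate of $a$, and \eqref{eq:ratio} gives
\[
 \ip u{v(a^i,p_i)}\ge\frac{bM}{n-1}>4b>2(1-c)\ge1-c_i .
\]
All these inequalities are strict. A neighbourhood of $u$ in the orthant
thus lies in $\Gamma(\Phi)\setminus\Gamma(\Phi_p)$, which proves the first
inequality.
\end{proof}

Placing ladders $\Phi^1,\ldots,\Phi^N$ at $P_1,\ldots,P_N$ defines a finite
system with values in $I\cup\{0,1\}$. Let $S_N$ be the closure of the set of
volumes of these systems.

\begin{proposition}[Rank of the arrangement]\label{prop:lower}
The point $N^n$ has rank at least $\theta\cdot N$ in $S_N$.
\end{proposition}
\begin{proof}
Let $y$ be the volume given by ladders of heights $\alpha_1,\ldots,\alpha_N$.
We prove by induction on $\alpha=\alpha_1\oplus\cdots\oplus\alpha_N$ that
$\rk_{S_N}(y)\ge\alpha$. Let $\xi<\alpha$. By (O3), some $\alpha_j$ can be
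lowered to an ordinal $\beta$ so that the natural sum remains at least
$\xi$. Replace $\Phi^j$ by the ladders of height $\beta$ from Lemma
\ref{lem:ladder}. By Lemma \ref{lem:deficit}, the new volumes are smaller
than $y$ and converge to $y$. By induction they have rank at least $\xi$.
Hence $y$ has rank greater than $\xi$, which completes the induction. Now
take all the ladders to be empty.
\end{proof}

\section{Removing the reduced boundary}\label{sec:remove}

The pairs attached to these systems by Lemma \ref{lem:pairs} have boundary
components of coefficient $1$. The following proposition contracts all of
them at an arbitrarily small cost in volume.

\begin{proposition}[Approximation by klt pairs]\label{prop:klt}
Let $\varphi$ be a finite system on the arrangement $(\PP^n,B)$, with values
in $I\cup\{0,1\}$ and with $\vol(\varphi)>0$. Then
$\vol(\varphi)\in\overline{\KK_n(I)}$.
\end{proposition}
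\begin{proof}
For an integer $t\ge2$, define $\varphi^t$ by changing $\varphi$ to $0$ at the
weights $(t,1)$ and $(1,t)$ on every stratum $B_i\cap B_j$. By Lemma
\ref{lem:trunc} and Proposition \ref{prop:lipschitz},
$\vol(\varphi^t)\to\vol(\varphi)$. It is enough to show that
$\vol(\varphi^t)\in\KK_n(I)$ whenever $\vol(\varphi^t)>0$. Fix such a $t$,
and put $\epsilon=1/(dt)$.

Let $0\ne s\in R_m(\varphi^t)$, viewed as a homogeneous polynomial of degree
$mN$. Fix $i$, let $x_i$ be a linear equation of $B_i$, and write
$s=x_i^e\,g$ with $g|_{B_i}\ne0$. For $j\ne i$, let $\nu$ be the monomial
valuation with weight $t$ on $B_i$ and weight $1$ on $B_j$. Then
\[
 m\le\nu(s)=te+\nu(g)\le te+\ord_{B_i\cap B_j}(g|_{B_i}).
\]
The $d-1$ intersections $B_i\cap B_j$ are distinct hyperplanes of $B_i$.
Comparing degrees gives $mN\ge(d-1)(m-te)$. As $d-1=N+n$, it follows that
$(d-1)te\ge nm$, and so $e\ge\epsilon m$. This holds for every $i$.
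Consequently
\begin{equation}\label{eq:fixed}
 \nu_{W,v}(s)\ge\epsilon m\qquad\text{for all }W,\ v
 \text{ and all }s\in R_m(\varphi^t).
\end{equation}

Let $(Y,\Delta_Y)$ realise $\varphi^t$ as in the last assertion of Lemma
\ref{lem:pairs}. Put $D=\lfloor\Delta_Y\rfloor$ and
$\Theta=\Delta_Y-\frac\epsilon2D$. The pair $(Y,\Theta)$ has simple normal
crossings and coefficients below $1$, so it is klt. For a component $E$ of
$D$, formulas \eqref{eq:orders} and \eqref{eq:fixed} give
\begin{equation}\label{eq:margin}
 \ord_Es+m\,\Theta_E\ge\epsilon m/2\qquad(s\in R_m(\varphi^t)).
\end{equation}
Hence $H^0(Y,\lfloor m(K_Y+\Theta)\rfloor)=R_m(\varphi^t)$ for all $m$. In
particular $K_Y+\Theta$ is big. The model $(X,\Theta_X)$ provided by (G4) is
klt, the divisor $K_X+\Theta_X$ is ample, and its volume is
$\vol(\varphi^t)$.

Suppose that a component $E$ of $D$ is not contracted on $X$. Write
$K_X+\Theta_X$ as a real combination of effective Cartier divisors, and lower
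the coefficients slightly to rational numbers. We obtain an ample
$\Q$-Cartier $\Q$-divisor $A\le K_X+\Theta_X$ such that $E$ has coefficient
less than $\epsilon/2$ in the difference. For sufficiently divisible $m$,
some section of $mA$ does not vanish along $E$. It gives a form
$s\in R_m(\varphi^t)$ with $\ord_Es+m\Theta_E<\epsilon m/2$, contrary to
\eqref{eq:margin}.

All components of $D$ are therefore contracted. The nonzero coefficients of
$\Theta_X$ are values of $\varphi^t$ other than $0$ and $1$, so they belong
to $I$.
\end{proof}

\section{The order type of the volume sets}

\begin{theorem}[Order type of log canonical volumes]\label{thm:main}
Let $n\ge2$, let $I\subseteq[0,1]$ be a DCC set, and define $\tau$ by
\eqref{eq:theta}. Then
\[
 |\KK_n(I)|=|\VV_n(I)|=\omega^{\omega^{\tau+1}} .
\]
In the closure of either set, the ranks which occur are exactly the ordinals
below $\omega^{\tau+1}$, and for each integer $N\ge2$ the point $N^n$ has
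rank at least $\omega^\tau\cdot N$.
\end{theorem}
\begin{proof}
By Corollary \ref{cor:upper} and (O1), each bounded initial segment of
$\VV_n(I)$ has order type below $\omega^{\theta\cdot N+1}$ for some $N$.
Hence $|\VV_n(I)|\le\omega^{\theta\cdot\omega}$. The same corollary shows
that every point of the closure has rank below $\theta\cdot\omega$.

By Lemma \ref{lem:deficit} and Proposition \ref{prop:klt}, the set $S_N$ is
contained in $\overline{\KK_n(I)}$. Proposition \ref{prop:lower} shows that
$N^n$ has rank at least $\theta\cdot N$ in this closure. Thus all ranks below
$\theta\cdot\omega$ occur, and (O1) gives
$|\KK_n(I)|\ge\omega^{\theta\cdot N}$ for every $N\ge2$. Therefore
\[
 \omega^{\theta\cdot\omega}\le|\KK_n(I)|\le|\VV_n(I)|
 \le\omega^{\theta\cdot\omega},
\]
and $\theta\cdot\omega=\omega^{\tau+1}$.
\end{proof}

If the points of $C\setminus\{1\}$ have a largest rank $r$, then
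$\tau+1=r+n$. Otherwise the supremum $\mu$ of their ranks is a limit ordinal,
and $\tau=\mu$. These are the two formulas stated in the introduction.

\begin{corollary}[Stable pairs]
The volumes of $n$-dimensional stable pairs with coefficients in $I$ have
order type $\omega^{\omega^{\tau+1}}$. In particular the volumes of stable
$n$-folds without boundary have order type $\omega^{\omega^n}$.
\end{corollary}
\begin{proof}
A stable pair is a projective semi-log canonical pair with ample log
canonical divisor, so the set in question contains $\KK_n(I)$. Conversely,
normalisation expresses the volume of a stable pair as a sum of elements of
$\VV_n(I\cup\{1\})$. Adjoining $1$ to $I$ does not change $\tau$. The set
$\VV_n(I\cup\{1\})$ has a positive minimum, so sums bounded by $w$ have
boundedly many terms. These sums are well ordered. By Corollary
\ref{cor:upper} and (O2), they lie in a compact set with
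$\rho<\theta\cdot\omega$. The upper bound follows from (O1).
\end{proof}

\begin{remark}
The restriction $n\ge2$ is necessary, since
$\VV_1(\varnothing)=\{2,4,6,\ldots\}$ has order type $\omega$.
\end{remark}

\section{The sharper bound for global quotients}

Let $\QQ_n$ be the set of numbers $\vol(K_X)/\#G$, where $X$ is a smooth
projective $n$-fold of general type and $G$ is a finite subgroup of
$\operatorname{Aut}(X)$. This set was shown to be well ordered in
\cite[Theorem 1.4]{HMX13}. It is contained in $\VV_n(I)$ for the standard
coefficient set $I$. Its order type is nevertheless much smaller, because the
systems that occur are determined by lattices.

\begin{theorem}[Order type for global quotients]
For every $n\ge2$ we have $|\QQ_n|=\omega^\omega$.
\end{theorem}
\begin{proof}
Let $X'=X/G$, and let $\Delta'$ be the branch divisor with its standard
coefficients. The pair $(X',\Delta')$ is klt of volume $\vol(K_X)/\#G$, and
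its $m$-canonical forms are the $G$-invariant regular $m$-canonical forms on
$X$. For a divisor $E$ over $X'$, let $e(E)$ be its ramification index in the
function field of $X$. A regular form on $X$ stays regular on all higher
smooth models. A rational $m$-canonical form $s$ on $X'$ therefore pulls back
to a regular form on $X$ exactly when
\begin{equation}\label{eq:ramification}
 \ord_Es+m(1-1/e(E))\ge0\qquad\text{for all divisors }E\text{ over }X'.
\end{equation}

Suppose that the volume is at most $w$, and take a fibre $(Z,B)$ as in (G2).
A prime divisor on $Z$ outside $B$ is a divisor on $X'$ outside $\Delta'$, so
it is unramified. Hence the forms satisfying \eqref{eq:ramification} lie in
$H^0(Z,m(K_Z+B))$. Moreover, by purity of the branch locus, the normalisation
of $Z$ in the function field of $X$ is \'etale over $Z\setminus B$.

Near a general point of a stratum $W$ of codimension $k$, the local
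fundamental group of $Z\setminus B$ is $\Z^k$. Let $A_W\subseteq\Z^k$ be the
kernel of the local monodromy. A small loop around $E_{W,v}$ has class $v$,
so $e(E_{W,v})$ is the order of $v$ in $\Z^k/A_W$. By \eqref{eq:orders}, the
conditions \eqref{eq:ramification} reduce to
\[
 \nu_{W,v}(s)\ge m\qquad\text{for all }W\text{ and all }
 v\in A_W\cap\Z_+^k .
\]
The volume is thus that of the system which equals $0$ on each
$A_W\cap\Z_+^k$ and $1$ elsewhere. By Lemma \ref{lem:fibre}, it can be
computed on one of finitely many fixed models.

The subgroups of $\Z^k$ form a compact subspace of $\{0,1\}^{\Z^k}$. This
space has $\rho\le k$; the fact is well known, and we recall the reason. Given
a subgroup $A$, consider the subgroups which contain a finite generating set
of $A$ and omit representatives of the finitely many nonzero cosets of $A$ in
its saturation. They form a neighbourhood of $A$, and all of them except $A$
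have larger rank as abelian groups.

By Lemma \ref{lem:trunc} and Proposition \ref{prop:lipschitz}, the volume
depends continuously on the tuple $(A_W)_W$. It follows from (O2) that
$\QQ_n\cap(0,w]$ lies in a compact set with finite $\rho$. Now (O1) gives
$|\QQ_n|\le\omega^\omega$.

For the lower bound, fix a curve of genus $2$ and a smooth projective
$(n-1)$-fold $X_0$ with ample canonical divisor. Given
$m_1,\ldots,m_N\ge2$, take cyclic covers of the curve of degrees $m_i$, each
totally branched at exactly two points, with disjoint branch sets. Their
fibre product is a smooth connected curve $X_1$ with an action of
$G=\prod_i\Z/m_i$. For $X=X_1\times X_0$, the Hurwitz formula gives
\[
 \frac{\vol(K_X)}{\#G}
 =n\vol(K_{X_0})\Bigl(2+2\sum_{i=1}^N\Bigl(1-\frac1{m_i}\Bigr)\Bigr).
\]
Letting the $m_i$ tend to infinity one at a time produces a point of rank at
least $N$ in $\overline{\QQ_n}$. Hence $|\QQ_n|\ge\omega^N$ for every $N$.
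\end{proof}

\end{document}
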